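\documentclass[11pt]{article}
\usepackage{amssymb, amsthm, amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\dt}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ot}{\otimes}
\newcommand{\omin}{\otimes_{\min}}
\newcommand{\omax}{\otimes_{\max}}
\newcommand{\HS}{{\rm HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title{Almost representations and lifting in tensor products}
\author{Claude}
\date{Autonomous unpublished manuscript}

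\begin{document}

\maketitle

\begin{abstract}
Let $A$ and $B$ be nonzero $C^*$-algebras and let $\gamma$ be any $C^*$-norm on their algebraic tensor product. We show that $A\ot_\gamma B$ has the local lifting property (LLP) if and only if one of the factors is nuclear and the other has the LLP. In particular, $C^*(\F_2\times \F_2)$ does not have the LLP, which answers a question of Ozawa, and a discrete group $G$ is amenable if and only if $C^*(G\times G)$ has the LLP. We also show that every exact $C^*$-algebra with the LLP is nuclear.

It follows that Lin's theorem on full almost representations, applied to the cone over $A\omin A,$ characterizes nuclearity. For $\F_2\times\F_2$ we construct almost representations which stay far from all representations, whatever direct summand is added to them.
\end{abstract}

\section{Introduction}

Let $H$ be a separable Hilbert space of infinite dimension and $\pi: B(H)\to B(H)/{\cal K}$ the map onto the Calkin algebra. H. Lin showed that an almost representation which is large modulo the compact operators is close to a representation. His result \cite[Theorem 1.3]{Lin} is the following.

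\begin{quote}
{\bf (L)} Let $C$ be a separable nuclear quasidiagonal $C^*$-algebra satisfying the UCT. Given $\ep>0,$ a finite set ${\cal F}\subset C$ and $0<\sigma\le 1,$ there are $\dt>0$ and a finite set ${\cal G}\subset C$ such that every positive linear contraction $L:C\to B(H)$ with
\[
\|L(ab)-L(a)L(b)\|<\dt,\qquad \|\pi(L(a))\|\ge\sigma\|a\|\qquad (a,b\in{\cal G})
\]
is within $\ep$ on ${\cal F}$ of a homomorphism $C\to B(H).$
\end{quote}

He deduced the corresponding statement for almost multiplicative maps from a countable amenable group to $U(B(H))$ \cite[Theorem 1.5]{Lin}. He also showed that the second condition, called fullness, is needed. This paper is about the other principal hypothesis.

\medskip
{\bf Q1}: Are full almost representations close to representations in the absence of amenability? For example, if two pairs of unitaries almost commute with each other, are they close to commuting pairs after a suitable direct summand is added?
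\medskip

Amenability first enters \cite{Lin} through the Choi--Effros lifting theorem \cite{CE}, which replaces an almost multiplicative map by a completely positive one (see \cite[Proposition 2.8 and Lemma 7.2]{Lin}). This step cannot be avoided, since a compression of a representation is completely positive. Outside the nuclear class it is supplied by Kirchberg's local lifting property, the LLP \cite{Ki}. The LLP is accordingly a basic hypothesis in the stability theorems of Willett \cite{Wi} and of Fournier-Facio and Willett \cite{FW} for non-amenable groups. Full $C^*$-algebras of free groups have it, and it is preserved by tensoring with a nuclear algebra. So {\bf Q1} leads to the next question.

\medskip
{\bf Q2}: When does a tensor product of $C^*$-algebras have the LLP? Does $C^*(\F_2\times\F_2)=C^*(\F_2)\omax C^*(\F_2)$ have it?
\medskip

The question about $\F_2\times \F_2$ was raised by Ozawa (see \cite{Oz1}, \cite{Oz2}, and also \cite{Pi2}, \cite{ISW}). Groups whose full $C^*$-algebras fail the LLP were found by Thom \cite{Th} and by Ioana, Spaas and Wiersma \cite{ISW}. Their arguments use property (T) or its relative version, which $\F_2\times\F_2$ lacks. Ioana \cite{Io} proved that $\F_2\times\F_2$ is not flexibly stable in the Hilbert--Schmidt norm. This rules out corrections on a slightly larger space, whereas the LLP allows an enlargement of any dimension. Enders and Shulman \cite{ES} showed that the LLP for this algebra is equivalent to ${\rm Ext}$ being a group. That $C^*(\F_2)\omin C^*(\F_2)$ fails the LLP can be deduced from \cite{Ki} and the negative solution of the Connes embedding problem \cite{JNVWY}, which we do not use.

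Our main theorem answers {\bf Q2} for all $C^*$-algebras and all tensor norms.

\begin{thm}\label{Main}
Let $A$ and $B$ be nonzero $C^*$-algebras and let $\gamma$ be a $C^*$-norm on the algebraic tensor product $A\odot B.$ Then $A\ot_\gamma B$ has the LLP if and only if one of $A,$ $B$ is nuclear and the other has the LLP.
\end{thm}

One half of the proof also gives the following. By the results of \cite{Ki}, it was known for quotients of $C^*$-algebras with the weak expectation property. Thus it would have followed from Kirchberg's QWEP conjecture, which is false by \cite{JNVWY}.

\begin{thm}\label{Texact}
Every exact $C^*$-algebra with the LLP is nuclear.
\end{thm}

To return to {\bf Q1}, call a separable $C^*$-algebra $C$ {\it fully stable} if it has the following property. Whenever $L_n:C\to B(H)$ are self-adjoint linear maps such that, for all $a,b\in C,$
\begin{equation}\label{fullstable}
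\sup_n\|L_n(a)\|<\infty,\quad \lim_n\|L_n(ab)-L_n(a)L_n(b)\|=0,\quad \inf_n\|\pi(L_n(a))\|\ge\|a\|,
\end{equation}
there are homomorphisms $h_n:C\to B(H)$ with $\|L_n(a)-h_n(a)\|\to 0$ for all $a\in C.$ Then {\bf (L)} has a converse.

\begin{cor}\label{Cchar}
For a unital separable $C^*$-algebra $A$ the following are equivalent:

{\rm (1)} $A$ is nuclear;

{\rm (2)} $A\omax A$ has the LLP;

{\rm (3)} $A\omin A$ has the LLP;

{\rm (4)} $C_0((0,1])\ot (A\omin A)$ is fully stable.
\end{cor}

For groups we obtain the next theorem. No free subgroups or approximation properties are assumed.

\begin{thm}\label{Tgroup}
If a discrete group $\Gamma$ contains the direct product of two non-amenable groups, then $C^*(\Gamma)$ does not have the LLP. In particular, a discrete group $G$ is amenable if and only if $C^*(G\times G)$ has the LLP.
\end{thm}

Finally, the example in {\bf Q1} has a negative answer in a strong form. For an operator $x$ defined on $\C^n,$ write $\|x\|_2=(\Tr(x^*x)/n)^{1/2}.$

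\begin{thm}\label{Tcounter}
Let $G=\F_2\times\F_2$ and let ${\cal F}$ be the set of its four standard generators. There is $\ep_0>0$ with the following property. For every $\dt>0$ and every finite set ${\cal G}\subset G$ there are $n$ and a map $\phi:G\to U(M_n)$ such that
\[
\|\phi(fg)-\phi(f)\phi(g)\|<\dt\qquad (f,g\in{\cal G}),
\]
while, for every unitary representation $h$ of $G$ on any Hilbert space $K$ and every isometry $W:\C^n\to K,$
\[
\max_{f\in{\cal F}}\|h(f)W-W\phi(f)\|_2\ge\ep_0 .
\]
\end{thm}

The proof of Theorem \ref{Main} has two independent parts. The first produces almost commuting families of unitary matrices which have a uniform spectral gap against all exactly commuting families. The matrices are modelled on those of Ioana \cite{Io}, who also used small rotations in tensor powers of $M_2,$ and quantum expanders to bound the number of generators. The added step is Lemma \ref{Ltwice}, which replaces arbitrary commuting families by one canonical finite dimensional pair. It consists of two applications of the square root argument of Connes \cite{Co} and Bekka \cite{Be}.

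The second part lets any non-nuclear $C^*$-algebra play the role of a free group. We label the edges of a tree by independent random unitaries and show that the resulting cocycle gives a normal representation of a Bernoulli crossed product. This was suggested by the measurable solution of von Neumann's problem due to Gaboriau and Lyons \cite{GL}, although their theorem is not needed.

Section 2 lists the known results that we use. Sections 3 and 4 contain the two parts just described, and Section 4 ends with the proof of Theorem \ref{Texact}. Theorem \ref{Main} and Corollary \ref{Cchar} are proved in Section 5, and Theorem \ref{Tgroup} in Section 6. In Section 7 we prove Theorem \ref{Tcounter} and show that the size of our matrices, which is exponential in $\dt^{-2}$ for commutators of norm $\dt,$ is of the least possible order.

\section{Lifting and Standard Forms}

\begin{df}
We write $\tilde A$ for $A$ if $A$ is unital, and for its unitization otherwise. We abbreviate ``unital completely positive'' to u.c.p. The normalized trace on a matrix algebra is $\tr.$

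If $E$ is a finite dimensional Hilbert space, then $\bar E$ is its conjugate and $\bar u$ is the conjugate of $u\in B(E).$ We identify $K\ot\bar E$ with the space of operators $E\to K,$ equipped with the Hilbert--Schmidt norm $\|\cdot\|_{\HS}.$ Thus $(a\ot\bar u)\xi=a\xi u^*.$ We write $\Pi_E$ for the projection of $E\ot\bar E$ onto the multiples of the identity operator.
\end{df}

\begin{df}
A $C^*$-algebra $C$ has the {\it local lifting property} if, for every u.c.p.\ map from $\tilde C$ to a quotient $D/J$ of a unital $C^*$-algebra, the restriction to each finite dimensional operator system has a u.c.p.\ lift to $D.$
\end{df}

We use the LLP only through the following theorem of Kirchberg (see \cite{Ki} and \cite[Sections 13.1 and 13.2]{BO}).

\begin{thm}\label{TKi}
A $C^*$-algebra $C$ has the LLP if and only if $C\omax B(H)=C\omin B(H).$ In that case $C\omax D=C\omin D$ for every countable product $D$ of matrix algebras. The algebra $C^*(\F_\infty)$ has the LLP.
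\end{thm}

We also recall that the product of two completely positive contractions with commuting ranges is a completely positive contraction on the maximal tensor product \cite[Section 3.5]{BO}.

\begin{thm}[Haagerup \cite{Ha1}]\label{Tstd}
Let $M$ be a von Neumann algebra in standard form on $L^2(M),$ with conjugation $J.$ Each normal state $\omega$ is the vector state of a unique vector $\xi_\omega$ in the positive cone, and
\[
\|\xi_\omega-\xi_{\omega'}\|^2\le\|\omega-\omega'\|.
\]
For a unitary $u\in M,$ the vector of the state $\omega(u^*\,\cdot\,u)$ is $uJuJ\xi_\omega.$
\end{thm}

The standard form of $M\ot B(E)$ is $L^2(M)\ot E\ot\bar E.$ On it, $(1\ot u)J(1\ot u)J=1\ot u\ot\bar u.$

\begin{thm}[Haagerup {\cite[Lemma 2.2]{Ha2}}, after Connes \cite{Co}]\label{Tinj}
If a finite von Neumann algebra is not injective, then it contains a nonzero central projection $z$ and unitaries $y_1,\dots,y_n$ such that $\|\sum_i zy_i\ot\overline{zy_i}\|_{\min}<n.$
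\end{thm}

\begin{thm}[Hastings \cite{Has}; see also \cite{Pi1}]\label{Texp}
There are integers $d\ge2$ and $m_0\ge2$ such that, on every finite dimensional Hilbert space $E$ with $\dim E\ge m_0,$ there are unitaries $w_1,\dots,w_{d-1}$ with
\[
\Big\|\frac1{d-1}\sum_{k=1}^{d-1}w_k\ot\bar w_k-\Pi_E\Big\|\le\frac12 .
\]
\end{thm}

We fix $d$ and $m_0$ for the rest of the paper. If $S$ is the average in Theorem \ref{Texp}, then $1-\Pi_E=(1-S)+(S-\Pi_E)(1-\Pi_E).$ Hence, for every Hilbert space $K$ and $\eta\in E\ot\bar E\ot K,$
\begin{equation}\label{exp}
\|\eta-(\Pi_E\ot1)\eta\|\le2\max_{k<d}\|(w_k\ot\bar w_k\ot1)\eta-\eta\|.
\end{equation}

\section{Almost commuting unitaries}

\begin{lem}\label{Lroot}
Let $M\subset B(K)$ be a von Neumann algebra, $E$ a finite dimensional Hilbert space and $\psi\in K\ot E$ a unit vector. There is a unit vector $\xi\in L^2(M)\ot E\ot\bar E$ such that, for all unitaries $b\in M,$ $a\in M'$ and $u,v\in B(E),$
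\begin{align}
\|(b\ot v\ot1)\xi-\xi\|&=\|(b\ot v)\psi-\psi\|,\label{root1}\\
\|(1\ot u\ot\bar u)\xi-\xi\|^2&\le2\|(a\ot u)\psi-\psi\|.\label{root2}
\end{align}
\end{lem}

\begin{proof}
Let $\omega$ be the vector state of $\psi$ on $M\ot B(E)$ and put $\xi=\xi_\omega.$ The square of either side of \eqref{root1} is $2-2\re\omega(b\ot v).$ Since $a\ot1$ commutes with $M\ot B(E),$ the vector state of $(a\ot u)\psi$ on this algebra is $\omega'=\omega((1\ot u)^*\,\cdot\,(1\ot u)).$ Therefore $\|\omega'-\omega\|\le2\|(a\ot u)\psi-\psi\|.$ As $\xi_{\omega'}=(1\ot u\ot\bar u)\xi,$ Theorem \ref{Tstd} gives \eqref{root2}.
\end{proof}

\begin{lem}\label{Ltwice}
Let $u_k,v_k$ $(1\le k\le d)$ be unitaries on a finite dimensional Hilbert space $E.$ Let $a_k,b_k$ be unitaries on a Hilbert space $K$ with $a_kb_l=b_la_k$ for all $k,l.$ Suppose that a unit vector $\psi\in K\ot E$ satisfies
\[
\|(a_k\ot u_k)\psi-\psi\|\le\ep,\qquad \|(b_k\ot v_k)\psi-\psi\|\le\ep\qquad(1\le k\le d).
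\]
Then there is a unit vector $\eta\in E\ot\bar E\ot\bar E\ot E$ such that, with $\alpha=\sqrt{2\ep},$
\begin{equation}\label{twice}
\|(u_k\ot\bar u_k\ot1\ot1)\eta-\eta\|\le\alpha,\qquad
\|(v_k\ot1\ot\bar v_k\ot1)\eta-\eta\|\le\alpha
\end{equation}
for all $k.$
\end{lem}

\begin{proof}
Let $M$ be the von Neumann algebra generated by the $b_k.$ Then $a_k\in M'.$ By Lemma \ref{Lroot}, there is a unit vector $\xi\in L^2(M)\ot(E\ot\bar E)$ with
\[
\|(1\ot(u_k\ot\bar u_k))\xi-\xi\|\le\alpha,\qquad \|(b_k\ot(v_k\ot1))\xi-\xi\|\le\ep .
\]
Now apply Lemma \ref{Lroot} to $\xi,$ to the space $E\ot\bar E$ and to the von Neumann algebra $\C1\subset B(L^2(M)).$ This time the $b_k$ lie in the commutant. We obtain a unit vector $\eta\in(E\ot\bar E)\ot\overline{(E\ot\bar E)}.$ The first inequality in \eqref{twice} follows from \eqref{root1} and the second from \eqref{root2}.
\end{proof}

\begin{df}\label{Dmatrices}
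Let $m\ge m_0$ and $t=m^{-1/2}.$ Put
\[
X=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad Z=\begin{pmatrix}1&0\\0&-1\end{pmatrix},
\]
and let $X_j,$ $Z_j$ be their copies in the $j$-th factor of $(\C^2)^{\ot m}.$ For $\theta\in\Sigma=\{-1,1\}^m$ put $U_\theta=\prod_{j=1}^m\exp(it\theta_jX_j).$ Let $w_k$ and $w_k'$ be the unitaries given by Theorem \ref{Texp} on $\ell^2(\Sigma)$ and on $\C^m,$ respectively. On
\[
E_m=\ell^2(\Sigma)\ot\C^m\ot(\C^2)^{\ot m}
\]
define the unitaries
\begin{align*}
u_k&=w_k\ot1\ot1, & v_k&=1\ot w_k'\ot1\qquad(1\le k<d),\\
u_d&=\sum_{\theta\in\Sigma}e_{\theta\theta}\ot1\ot U_\theta, & v_d&=\sum_{j=1}^m1\ot e_{jj}\ot Z_j .
\end{align*}
We write $u_k^{(m)},$ $v_k^{(m)}$ when $m$ varies. The unitaries $u_k$ and $v_l$ commute unless $k=l=d.$ Since $\|U_\theta Z_j-Z_jU_\theta\|=2\sin t,$ we have
\begin{equation}\label{comm}
\|u_kv_l-v_lu_k\|\le2m^{-1/2}\qquad(1\le k,l\le d).
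\end{equation}
\end{df}

\begin{lem}\label{Lmono}
For the unitaries of Definition \ref{Dmatrices}, if a unit vector $\eta$ satisfies \eqref{twice} for all $k,$ then $\alpha>1/60.$
\end{lem}

\begin{proof}
Number the legs of $E_m\ot\bar E_m\ot\bar E_m\ot E_m$ from $1$ to $4.$ We indicate by a superscript the leg on which an operator acts. Note that $X$ and $Z$ are real matrices. Let $\Pi$ be the projection $\Pi_{\ell^2(\Sigma)}$ acting on legs $1$ and $2,$ and let $\Pi'$ be $\Pi_{\C^m}$ acting on legs $1$ and $3.$ By \eqref{exp},
\[
\|\eta-\Pi\eta\|\le2\alpha,\qquad\|\eta-\Pi'\eta\|\le2\alpha .
\]
Consider the contractions
\[
R=2^{-m}\sum_{\theta\in\Sigma}U_\theta^{[1]}\bar U_\theta^{[2]},\qquad R'=\frac1m\sum_{j=1}^mZ_j^{[1]}Z_j^{[3]} .
\]
The compression of $e_{\theta\theta}\ot \bar e_{\theta'\theta'}$ by $\Pi$ is $2^{-m}\Pi$ if $\theta=\theta',$ and zero otherwise. Hence $\Pi\,u_d^{[1]}\bar u_d^{[2]}\,\Pi=R\Pi.$ It follows that $\|R\Pi\eta-\eta\|\le2\alpha+\alpha+2\alpha.$ In the same way $\Pi'v_d^{[1]}\bar v_d^{[3]}\Pi'=R'\Pi'$ and $\|R'\Pi'\eta-\eta\|\le5\alpha.$ Therefore
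\begin{equation}\label{seven}
\|R\eta-\eta\|\le7\alpha,\qquad\|R'\eta-\eta\|\le7\alpha .
\end{equation}

Averaging over each sign $\theta_j$ separately, we find
\[
R=\prod_{j=1}^m\cos\big(t(X_j^{[1]}-X_j^{[2]})\big)=(\cos2t)^{Q},\qquad\text{where}\quad Q=\frac12\sum_{j=1}^m\big(1-X_j^{[1]}X_j^{[2]}\big).
\]
The spectrum of $Q$ lies in $\{0,1,\dots,m\}.$ Since $0<2t<\pi/2,$ we have $0<\cos 2t\le e^{-2t^2},$ and so $(\cos2t)^m<1/2.$ The function $s\mapsto1-(\cos2t)^s$ is concave and vanishes at $0.$ Hence $1-R\ge Q/2m,$ and
\[
4(1-R)+(1-R')\ge\frac1m\sum_{j=1}^m\big(2-X_j^{[1]}X_j^{[2]}-Z_j^{[1]}Z_j^{[3]}\big).
\]
The self-adjoint unitaries $X_j^{[1]}X_j^{[2]}$ and $Z_j^{[1]}Z_j^{[3]}$ anticommute, so their sum has norm $\sqrt2.$ Thus the right side is at least $2-\sqrt2.$ By \eqref{seven}, $35\alpha\ge2-\sqrt2,$ which gives $\alpha>1/60.$
\end{proof}

Lemmas \ref{Ltwice} and \ref{Lmono} together prove the following.

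\begin{thm}\label{Tgap}
Let $\kappa=10^{-4}$ and $m\ge m_0.$ For any unitaries $a_k,b_k$ $(1\le k\le d)$ on any Hilbert space $K$ with $a_kb_l=b_la_k$ for all $k,l,$ and any $\psi\in K\ot E_m,$
\[
\max_k\,\max\big\{\|(a_k\ot u_k^{(m)})\psi-\psi\|,\ \|(b_k\ot v_k^{(m)})\psi-\psi\|\big\}\ge\kappa\|\psi\| .
\]
\end{thm}

Exact commutation is essential here. For the almost commuting families $a_k=\bar u_k^{(m)}$ and $b_k=\bar v_k^{(m)}$ there is a nonzero invariant vector.

\section{Non-nuclear $C^*$-algebras}

\begin{lem}\label{Lfinite}
Let $A$ be a non-nuclear $C^*$-algebra and let $r,\ep>0.$ There are a von Neumann algebra $P$ with a faithful normal tracial state $\tau,$ unitaries $y_1,\dots,y_n\in P,$ a u.c.p.\ map $\Theta:\tilde A\to P,$ unitaries $a_1,\dots,a_n\in\tilde A$ and a positive contraction $e\in A$ such that
\begin{gather}
\Big\|\frac1n\sum_{i=1}^ny_i\ot\bar y_i\Big\|_{\min}\le r,\label{fin1}\\
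\tau(\Theta(e))>1-\ep,\qquad\re\tau(\Theta(a_i)y_i^*)>1-\ep\qquad(1\le i\le n).\label{fin2}
\end{gather}
\end{lem}

\begin{proof}
Since $A$ is not nuclear, $A^{**}$ is not injective (see \cite[Chapter 9]{BO}). So either its semifinite part or its type III part is not injective. Call that part $M,$ and let $\rho:\tilde A\to M$ be the canonical unital homomorphism. Then $\rho(A)$ is weak$^*$ dense in $M.$

We claim that there are a unital, non-injective, semifinite von Neumann subalgebra $M_0\subset M$ and normal u.c.p.\ maps $\Theta_s:M\to M_0$ $(s>0)$ such that $\Theta_s(y)\to y$ weak$^*$ as $s\to0,$ for all $y\in M_0.$ If $M$ is semifinite, take $M_0=M$ and $\Theta_s={\rm id}.$ If $M$ is of type III, then by Takesaki's structure theorem \cite[Theorem XII.1.1]{Ta} we may write
\[
M=M_0\rtimes_\vartheta\R\subset M_0\,\bar\ot\,B(L^2(\R))
\]
with $M_0$ semifinite. A crossed product of an injective algebra by $\R$ is injective \cite[Section 6]{Co}, so $M_0$ is not injective. Let $\Theta_s$ be the slice map given by the unit vector $s^{-1/2}1_{[0,s]}\in L^2(\R).$ For $y$ in the canonical copy of $M_0$ we have $\Theta_s(y)=s^{-1}\int_0^s\vartheta_{-x}(y)\,dx.$ This proves the claim.

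Fix a faithful normal semifinite trace on $M_0\subset B(K)$ and a net of projections $p_\nu\in M_0$ of finite trace increasing to $1.$ If all $p_\nu M_0p_\nu$ were injective, there would be conditional expectations ${\cal E}_\nu:B(p_\nu K)\to p_\nu M_0p_\nu.$ A point-weak$^*$ cluster point of the maps ${\cal E}_\nu(p_\nu\,\cdot\,p_\nu)$ would then be a conditional expectation onto $M_0.$ So some $p_\nu M_0p_\nu$ is not injective.

By Theorem \ref{Tinj}, there are a nonzero projection $z\in M_0$ of finite trace and finitely many unitaries $y_i$ of $P=zM_0z$ for which the average of the $y_i\ot\bar y_i$ has norm less than $1.$ If we replace the $y_i$ by all their products of length $l,$ listed with multiplicity, this average is replaced by its $l$-th power. So we may assume \eqref{fin1}. Let $\tau$ be the normalized restriction of the trace to $P.$

Put $\tilde y_i=y_i+1-z,$ a unitary of $M_0.$ Choose $s$ so that $\re\tau(z\Theta_s(\tilde y_i)zy_i^*)>1-\ep$ for all $i,$ and define $\Theta=z\Theta_s(\rho(\,\cdot\,))z.$ By Kaplansky's density theorem, each $\tilde y_i$ is a strong limit of unitaries $\rho(\exp(ix))$ with $x\in\tilde A$ self-adjoint. Also, the image under $\rho$ of an approximate identity of $A$ tends to $1.$ Since $\Theta_s$ is normal, we can choose $a_i$ and $e$ satisfying \eqref{fin2}.
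\end{proof}

\begin{df}\label{DBern}
Let $\F$ be the free group on $s_1,\dots,s_d.$ For $n\ge1$ let
\[
\Omega_n=\{1,\dots,n\}^{\F\times\{1,\dots,d\}}
\]
with the product of the uniform measures. We view $\omega(h,k)$ as a label on the edge from $h$ to $s_kh$ in the Cayley tree. The group $\F$ acts by $(g\omega)(h,k)=\omega(hg,k).$

Let $N_n=L^\infty(\Omega_n)\rtimes\F$ be the von Neumann crossed product, with canonical unitaries $\lambda_g$ and canonical trace $\tau_n.$ Let $N_n^0$ be the weak$^*$ dense $*$-subalgebra of finite sums $\sum_g\lambda_gf_g$ in which each $f_g$ depends on finitely many coordinates. Let $p_{k,i}$ be the characteristic function of $\{\omega:\omega(1,k)=i\},$ and put
\[
x_{k,i}=\lambda_{s_k}p_{k,i}\in N_n^0\qquad(1\le k\le d,\ 1\le i\le n).
\]
If $a_1,\dots,a_n$ are unitaries in a $C^*$-algebra, then $\sum_ia_i\ot x_{k,i}$ is a unitary for each $k.$
\end{df}

\begin{prop}\label{Pnormal}
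Let $A$ be a non-nuclear $C^*$-algebra and $\ep>0.$ There are $n\ge1,$ unitaries $a_1,\dots,a_n\in\tilde A,$ a positive contraction $e\in A,$ a Hilbert space ${\cal H}$ with a unit vector $\xi,$ a u.c.p.\ map $\Theta:\tilde A\to B({\cal H})$ and a normal unital representation $\sigma:N_n\to B({\cal H})$ such that the ranges of $\Theta$ and $\sigma$ commute and
\begin{equation}\label{normal}
\la\Theta(e)\xi,\xi\ra>1-\ep,\qquad \re\sum_{i=1}^n\la\Theta(a_i)\sigma(x_{k,i})\xi,\xi\ra>1-\ep\qquad(1\le k\le d).
\end{equation}
\end{prop}

\begin{proof}
Apply Lemma \ref{Lfinite} with $r=1/(2d).$ Since $\F$ is free, there is a unique map $c:\F\times\Omega_n\to U(P)$ with
\[
c(s_k,\omega)=y_{\omega(1,k)},\qquad c(gh,\omega)=c(g,h\omega)c(h,\omega).
\]
Let ${\cal H}=L^2(\Omega_n;L^2(P,\tau))$ and let $\xi$ be the constant function $1.$ Let $P$ act on ${\cal H}$ by left multiplication, and regard $\Theta$ as a map into $B({\cal H}).$ For $\zeta\in{\cal H}$ put
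\[
(\sigma(f)\zeta)(\omega)=f(\omega)\zeta(\omega),\qquad(\sigma(\lambda_g)\zeta)(g\omega)=\zeta(\omega)c(g,\omega)^* .
\]
This is a covariant pair, so it defines a $*$-representation $\sigma$ of $N_n^0,$ which commutes with $P.$ We have
\[
\la\Theta(a_i)\sigma(x_{k,i})\xi,\xi\ra=\frac1n\,\tau(\Theta(a_i)y_i^*),
\]
so \eqref{normal} follows from \eqref{fin2}. It remains to extend $\sigma$ to a normal representation of $N_n.$

Let $g\in\F$ have word length $|g|.$ Then $c(g,\omega)$ is a product of $|g|$ factors $y_i^{\pm1}.$ The signs depend only on $g,$ and the indices are the labels of the edges on the geodesic from $1$ to $g.$ These edges are distinct, so the indices are independent and uniformly distributed. Hence $\int c(g,\omega)\ot\overline{c(g,\omega)}\,d\omega$ is a product of $|g|$ factors, each of which is the average in \eqref{fin1} or its adjoint. Its norm is at most $r^{|g|}.$ Evaluating the state $\tau\ot\bar\tau,$ we obtain
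\[
\int|\tau(y\,c(g,\omega)^*)|^2\,d\omega\le\|y\|^2r^{|g|}\qquad(y\in P).
\]

Regard $y,y'\in P$ as constant functions in ${\cal H}.$ For $x=\sum_g\lambda_gf_g\in N_n^0,$
\[
\la\sigma(x)y,y'\ra=\sum_g\int f_g(\omega)\,\tau(y'^*y\,c(g,\omega)^*)\,d\omega .
\]
Since $\tau_n(x^*x)=\sum_g\int|f_g|^2,$ the Cauchy--Schwarz inequality gives
\[
|\la\sigma(x)y,y'\ra|\le\|y'^*y\|\Big(\sum_{g\in\F}r^{|g|}\Big)^{1/2}\tau_n(x^*x)^{1/2}.
\]
The series converges because $(2d-1)r<1.$

The vectors $\sigma(x)y,$ with $x\in N_n^0$ and $y\in P,$ span a dense subspace ${\cal H}_0$ of ${\cal H}.$ Left and right multiplications by elements of $N_n^0$ are bounded on $L^2(N_n,\tau_n).$ So, for each $\zeta\in{\cal H}_0,$ the functional $x\mapsto\la\sigma(x)\zeta,\zeta\ra$ on $N_n^0$ is bounded for the norm of $L^2(N_n,\tau_n).$ It therefore extends to a normal functional on $N_n.$ The extension is nonnegative at $x^*x$ for $x\in N_n^0,$ and so it is positive by Kaplansky's density theorem. In particular $\|\sigma(x)\zeta\|\le\|x\|\|\zeta\|.$ Thus $\sigma$ is contractive for the norm of $N_n,$ and its matrix coefficients on a dense subspace are normal. Hence it extends to a normal representation of $N_n.$
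\end{proof}

The algebra $P$ above need not admit matrix approximations. The algebra $N_n$ does, as is well known, and we need the following explicit ones.

\begin{lem}\label{Lmodels}
For each $n$ there are finite dimensional Hilbert spaces $V_m$ and unital $*$-homomorphisms $j_m:N_n^0\to B(V_m)$ such that, for each $x\in N_n^0,$ we have $\sup_m\|j_m(x)\|<\infty$ and $\tr(j_m(x))=\tau_n(x)$ for all large $m.$
\end{lem}

\begin{proof}
Choose homomorphisms $q_m$ from $\F$ onto finite groups $G_m$ which, on any given finite subset of $\F,$ are injective for all large $m.$ Let
\[
S_m=G_m\times\{1,\dots,n\}^{G_m\times\{1,\dots,d\}},
\]
and let $\F$ act on $S_m$ by $g(o,\ell)=(q_m(g)o,\ell).$ The map $\iota_m:S_m\to\Omega_n$ given by $\iota_m(o,\ell)(h,k)=\ell(q_m(h)o,k)$ is equivariant. Put $V_m=\ell^2(S_m).$ Let $j_m(\lambda_g)$ be the permutation unitary of $g,$ and let $j_m(f)$ be multiplication by $f\circ\iota_m.$ This defines $j_m,$ and $\|j_m(\lambda_gf)\|\le\|f\|.$

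If $g\ne1,$ then $g$ has no fixed point in $S_m$ for large $m,$ so $\tr(j_m(\lambda_gf))=0.$ Give $S_m$ the uniform measure. For large $m,$ the finitely many coordinates of $\iota_m(o,\ell)$ on which $f$ depends are independent and uniformly distributed. So $\tr(j_m(f))=\int f.$
\end{proof}

\begin{rem}\label{Rultra}
Let $D=\prod_mD_m$ be a product of matrix algebras and $\varpi$ a free ultrafilter. The quotient of $D$ by the ideal $J=\{(x_m):\lim_\varpi\tr(x_m^*x_m)=0\}$ is a von Neumann algebra with a faithful normal trace. Let $N$ be a von Neumann algebra with a faithful normal tracial state. A unital trace preserving $*$-homomorphism from a weak$^*$ dense $*$-subalgebra of $N$ into $D/J$ extends to a normal embedding of $N,$ and there is a conditional expectation of $D/J$ onto its image.
\end{rem}

{\bf The proof of Theorem \ref{Texact}:}
Suppose that $A$ is exact and has the LLP, but is not nuclear. Passing to $\tilde A,$ we may assume that $A$ is unital. Choose $\ep>0$ with $d(1-\ep)>\sqrt{2d-1}$ and apply Proposition \ref{Pnormal}. Put $T_k=\sum_ia_i\ot x_{k,i}.$ By \eqref{normal},
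\begin{equation}\label{big}
\Big\|\sum_{k=1}^d(T_k+T_k^*)\Big\|_{A\omax N_n}\ge2d(1-\ep).
\end{equation}

Let $D=\prod_mB(V_m).$ By Lemma \ref{Lmodels} and Remark \ref{Rultra}, $N_n$ is the range of a conditional expectation on $D/J.$ By Theorem \ref{TKi} and the exactness of $A,$
\[
A\omax(D/J)=\frac{A\omax D}{\overline{A\odot J}}=\frac{A\omin D}{A\omin J}=A\omin(D/J).
\]
Hence $A\omax N_n=A\omin N_n.$

Now represent $A$ faithfully on $K,$ and represent $N_n$ on $L^2(\Omega_n)\ot\ell^2(\F)$ as usual. Thus $f$ acts as $f\ot1,$ and $\lambda_g$ acts as the tensor product of the Koopman unitary of $g$ and the left translation $\lambda(g).$ Then $T_k=t_k\ot\lambda(s_k)$ for some unitaries $t_k$ on $K\ot L^2(\Omega_n).$ These define a representation of the free group $\F.$ By Fell's absorption principle and Kesten's formula,
\[
\Big\|\sum_{k=1}^d(T_k+T_k^*)\Big\|_{A\omin N_n}=\Big\|\sum_{k=1}^d(\lambda(s_k)+\lambda(s_k)^*)\Big\|=2\sqrt{2d-1}.
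\]
This contradicts \eqref{big}. \qed

\section{Tensor products}

{\bf The proof of Theorem \ref{Main}:}
Suppose first that $A$ is nuclear. Then $\gamma$ is unique, and
\begin{align*}
(A\ot B)\omax B(H)&=A\ot(B\omax B(H)),\\
(A\ot B)\omin B(H)&=A\ot(B\omin B(H)).
\end{align*}
Since $A\ne0,$ the canonical map between these algebras is injective if and only if $B\omax B(H)=B\omin B(H).$ So $A\ot B$ has the LLP if and only if $B$ does. The case that $B$ is nuclear is symmetric.

Now suppose that neither $A$ nor $B$ is nuclear and that $C=A\ot_\gamma B$ has the LLP. We will reach a contradiction. With $\kappa$ as in Theorem \ref{Tgap}, choose $\ep>0$ such that
\begin{equation}\label{choice}
\ep+2\sqrt{2\ep}<\frac{\kappa^2}{8d}.
\end{equation}
Apply Proposition \ref{Pnormal} and then Lemma \ref{Lmodels} to $A$ and to $B.$ We denote the resulting objects by
\[
a_i,\ e_A,\ {\cal H}_A,\ \xi_A,\ \Theta_A,\ \sigma_A,\ N_A^0\subset N_A,\ \tau_A,\ x_{k,i}^A,\ V_m^A,\ j_m^A,
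\]
and similarly for $B,$ with unitaries $b_i\in\tilde B.$

We first embed $N_A\,\bar\ot\,N_B$ in an ultraproduct, twisting the two factors by the matrices of Section 3. Let $u^{(m)}$ and $v^{(m)}$ be the representations of $\F$ on $E_m$ which send $s_k$ to $u_k^{(m)}$ and $v_k^{(m)},$ respectively. Put
\[
D=\prod_{m\ge m_0}B(V_m^A\ot V_m^B\ot E_m),
\]
and define unital $*$-homomorphisms $\alpha=(\alpha_m):N_A^0\to D$ and $\beta=(\beta_m):N_B^0\to D$ by
\[
\alpha_m(\lambda_gf)=j_m^A(\lambda_gf)\ot1\ot u^{(m)}(g),\qquad
\beta_m(\lambda_hf')=1\ot j_m^B(\lambda_hf')\ot v^{(m)}(h).
\]
By \eqref{comm}, the commutator of $u^{(m)}(g)$ and $v^{(m)}(h)$ has norm at most $2|g||h|m^{-1/2}.$ So the ranges of $\alpha$ and $\beta$ commute modulo the ideal $J$ of Remark \ref{Rultra}. Moreover, for all large $m,$
\begin{align*}
\tr\big(\alpha_m(\lambda_gf)\beta_m(\lambda_hf')\big)&=\tau_A(\lambda_gf)\,\tau_B(\lambda_hf')\,\tr\big(u^{(m)}(g)v^{(m)}(h)\big)\\
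&=\tau_A(\lambda_gf)\,\tau_B(\lambda_hf'),
\end{align*}
because the last product vanishes unless $g=h=1.$ Thus $\alpha$ and $\beta$ define a trace preserving $*$-homomorphism $N_A^0\odot N_B^0\to D/J.$ By Remark \ref{Rultra}, there is a u.c.p.\ map $\Phi:D\to N_A\,\bar\ot\,N_B$ such that
\begin{equation}\label{Phi}
\Phi(\alpha(x))=x\ot1,\qquad\Phi(\beta(x'))=1\ot x'\qquad(x\in N_A^0,\ x'\in N_B^0).
\end{equation}

Since $\sigma_A$ and $\sigma_B$ are normal, $\sigma_A\ot\sigma_B$ is a representation of $N_A\,\bar\ot\,N_B$ on ${\cal H}_A\ot{\cal H}_B.$ Its range commutes with that of the u.c.p.\ map $\Theta_A\ot\Theta_B,$ which is defined on $\tilde A\omin\tilde B.$ Define a linear functional $\chi$ on $\tilde A\odot\tilde B\odot D$ by
\[
\chi(c\ot x)=\big\la(\Theta_A\ot\Theta_B)(c)\,(\sigma_A\ot\sigma_B)(\Phi(x))\,(\xi_A\ot\xi_B),\ \xi_A\ot\xi_B\big\ra .
\]
It extends to a state on $\tilde A\omax\tilde B\omax D.$ Since $\gamma$ dominates the minimal norm, its restriction to $A\odot B\odot D$ is contractive for the norm of $C\omax D.$

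In $\tilde A\odot\tilde B\odot D$ consider the unitaries
\[
T_k=\sum_ia_i\ot1\ot\alpha(x_{k,i}^A),\qquad T_k'=\sum_i1\ot b_i\ot\beta(x_{k,i}^B)
\]
and the positive contractions $e=e_A\ot e_B\ot1$ and
\[
Y=1-\frac1{8d}\sum_{k=1}^d\big((T_k-1)^*(T_k-1)+(T_k'-1)^*(T_k'-1)\big).
\]
By \eqref{Phi} and \eqref{normal}, the real parts of $\chi(T_k)$ and $\chi(T_k')$ exceed $1-\ep.$ Hence $\chi(Y)>1-\ep.$ Also $\chi((1-e)^2)\le\chi(1-e)<2\ep.$ Since $Y-eYe=(1-e)Y+eY(1-e),$ the Cauchy--Schwarz inequality gives $\chi(eYe)>1-\ep-2\sqrt{2\ep}.$ The element $eYe$ lies in $A\odot B\odot D.$ So, by Theorem \ref{TKi} and \eqref{choice},
\begin{equation}\label{lower}
\|eYe\|_{C\omin D}=\|eYe\|_{C\omax D}>1-\frac{\kappa^2}{8d}.
\end{equation}

Finally we estimate the minimal norm directly. Represent $C$ faithfully and nondegenerately on a Hilbert space $K.$ This representation is the product of commuting representations of $A$ and $B,$ which we extend unitally to $\tilde A$ and $\tilde B.$ Let $Y_m$ be the image of $Y$ on $(K\ot V_m^A\ot V_m^B)\ot E_m.$ Then
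\[
\|eYe\|_{C\omin D}\le\sup_m\|Y_m\|.
\]
On this space $T_k$ and $T_k'$ act as $\hat a_k\ot u_k^{(m)}$ and $\hat b_k\ot v_k^{(m)},$ where
\[
\hat a_k=\sum_ia_i\ot j_m^A(x_{k,i}^A)\ot1,\qquad \hat b_k=\sum_ib_i\ot1\ot j_m^B(x_{k,i}^B).
\]
These are unitaries on $K\ot V_m^A\ot V_m^B,$ and every $\hat a_k$ commutes with every $\hat b_l.$ By Theorem \ref{Tgap}, $1-Y_m\ge\kappa^2/(8d)$ for all $m.$ This contradicts \eqref{lower}. \qed

\medskip
{\bf The proof of Corollary \ref{Cchar}:}
Nuclear algebras have the LLP, so (1), (2) and (3) are equivalent by Theorem \ref{Main}. Put $C_1=A\omin A$ and $C=C_0((0,1])\ot C_1.$

Assume (1). Then $C$ is nuclear. Being contractible, it satisfies the UCT and is quasidiagonal \cite{Vo}. Let $L_n$ satisfy \eqref{fullstable}. These maps define a homomorphism $C\to \ell^\infty(B(H))/c_0(B(H)).$ By the Choi--Effros theorem, there are completely positive contractions $L_n'$ with $\|L_n(a)-L_n'(a)\|\to0$ for all $a\in C.$ For any $\dt$ and ${\cal G},$ the maps $L_n'$ satisfy the hypotheses of {\bf (L)} with $\sigma=1/2$ when $n$ is large. As $C$ is separable, a diagonal argument gives (4).

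Assume (4). We prove (3) by a standard argument with quasicentral approximate identities, as in \cite{Ki}. Let $q:C^*(\F_\infty)\to C_1$ be a unital surjection with kernel $I,$ and regard $C^*(\F_\infty)$ as a subalgebra of $B(H).$ Let $(e_n)$ be an approximate identity for $I$ which is quasicentral in $C^*(\F_\infty).$ There is a homomorphism
\[
C\to \ell^\infty(B(H))/c_0(B(H)),\qquad f\ot q(x)\mapsto(f(1-e_n)x)_n .
\]
Choose a self-adjoint linear lift $(L_n)$ of it. Let $\rho$ be a faithful representation of $C$ on $H$ with $\rho(C)\cap{\cal K}=\{0\}.$ The maps $L_n\oplus\rho$ satisfy \eqref{fullstable}, so they are asymptotic to homomorphisms. Compressing these to the first summand and evaluating at $\iota\ot c,$ where $\iota(s)=s,$ we obtain completely positive contractions $\Psi_n:C_1\to B(H)$ with
\[
\lim_n\|\Psi_n(q(x))-(1-e_n)x\|=0\qquad(x\in C^*(\F_\infty)).
\]
Let $z\in C^*(\F_\infty)\odot B(H)$ and $z_n=((1-e_n)\ot1)z.$ Since $C^*(\F_\infty)$ has the LLP,
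\[
\|(q\ot{\rm id})(z)\|_{\max}\le\|z_n\|_{\max}=\|z_n\|_{\min}.
\]
Also $\|z_n-(\Psi_nq\ot{\rm id})(z)\|_{\min}\to0,$ so that $\limsup_n\|z_n\|_{\min}\le\|(q\ot{\rm id})(z)\|_{\min}.$ By Theorem \ref{TKi}, $C_1$ has the LLP. \qed

\section{Non-amenable Groups}

{\bf The proof of Theorem \ref{Tgroup}:}
For a discrete group $G,$ the algebra $C^*(G)$ is nuclear if and only if $G$ is amenable. Moreover, $C^*(G_1\times G_2)=C^*(G_1)\omax C^*(G_2).$ So Theorem \ref{Main} shows that $C^*(G_1\times G_2)$ fails the LLP when $G_1$ and $G_2$ are non-amenable.

If $\Lambda$ is a subgroup of $\Gamma,$ then $C^*(\Lambda)$ is a subalgebra of $C^*(\Gamma)$ and the range of a conditional expectation \cite[Section 2.5]{BO}. Hence the inclusion $C^*(\Lambda)\omax B(H)\to C^*(\Gamma)\omax B(H)$ is isometric. By Theorem \ref{TKi}, the LLP passes from $C^*(\Gamma)$ to $C^*(\Lambda).$ This proves the first assertion. For the second, it remains to note that $C^*(G\times G)$ is nuclear when $G$ is amenable. \qed

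\begin{rem}
Theorem \ref{Tgroup} applies to right-angled Artin groups whose graph has an induced $4$-cycle, to braid groups on at least six strands, and to mapping class groups of closed orientable surfaces of genus at least two. All of these contain $\F_2\times\F_2.$ It also applies to products of non-amenable torsion groups, which contain no free subgroups. If $G$ contains a copy of $G\times G,$ then $C^*(G)$ has the LLP exactly when $G$ is amenable.
\end{rem}

\section{Counterexamples}

{\bf The proof of Theorem \ref{Tcounter}:}
Let $x,y$ be free generators of $\F_2,$ and let $S$ be the cyclic shift $Se_k=e_{k+1}$ of $\C^d.$ On the space $\C^d\ot\C^d\ot\bar E_m,$ of dimension $n=d^2m4^m,$ define representations $\phi_1,\phi_2$ of $\F_2$ by
\begin{align*}
\phi_1(x)&=S\ot1\ot1,&\phi_1(y)&=\sum_ke_{kk}\ot1\ot\bar u_k^{(m)},\\
\phi_2(x)&=1\ot S\ot1,&\phi_2(y)&=\sum_k1\ot e_{kk}\ot\bar v_k^{(m)}.
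\end{align*}
Put $\phi(g_1,g_2)=\phi_1(g_1)\phi_2(g_2).$ By \eqref{comm}, the commutator of $\phi_1(g_1)$ and $\phi_2(g_2)$ has norm at most $2|g_1||g_2|m^{-1/2}.$ So $\phi$ is $\dt$-multiplicative on ${\cal G}$ when $m$ is large.

Let $h$ and $W$ be as in the statement, and let $\ep$ be the maximum appearing there. For $1\le k\le d$ put
\[
z_k=x^{1-k}yx^{k-1},\qquad a_k=h(z_k,1),\qquad b_k=h(1,z_k).
\]
Every $a_k$ commutes with every $b_l.$ Since $|z_k|<2d,$
\[
\|a_kW-W\phi_1(z_k)\|_{\HS}\le2d\ep\sqrt n,\qquad\|b_kW-W\phi_2(z_k)\|_{\HS}\le2d\ep\sqrt n .
\]
The subspace $e_1\ot e_1\ot\bar E_m$ is invariant under $\phi_1(z_k)$ and $\phi_2(z_k),$ which act on it as $\bar u_k^{(m)}$ and $\bar v_k^{(m)}.$ The restriction of $W$ to this subspace is a vector $\psi\in K\ot E_m$ of norm $\sqrt n/d.$ By the estimates above, each of $a_k\ot u_k^{(m)}$ and $b_k\ot v_k^{(m)}$ moves $\psi$ by at most $2d^2\ep\|\psi\|.$ Theorem \ref{Tgap} shows that $\ep\ge\ep_0:=\kappa/(2d^2).$ \qed

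\begin{exm}\label{Exfull}
Let $G=\F_2\times\F_2$ and let $\phi$ be as in Theorem \ref{Tcounter}. For every map $\phi':G\to U(B(H))$ and every representation $h$ of $G$ on $\C^n\oplus H,$
\[
\max_{f\in{\cal F}}\|\phi(f)\oplus\phi'(f)-h(f)\|\ge\ep_0 .
\]
To see this, let $W$ be the inclusion of the first summand. If $\phi'$ is an infinite multiple of a faithful representation of $C^*(G),$ then $\phi\oplus\phi'$ has the same defect as $\phi.$ Its linear extension to $\C[G]$ is isometric modulo the compact operators, for the norm of $C^*(G).$ So the statement of \cite[Theorem 1.5]{Lin} fails for $G,$ even with $\sigma=1$ and with fullness required on all of $\C[G].$
\end{exm}

\begin{exm}
Denote by $\phi^{(m)}$ the map constructed above from $E_m.$ The direct sum $\bigoplus_m\phi^{(m)}$ defines a unital homomorphism from $C^*(G)$ to the Calkin algebra. Suppose that it has a completely positive lift. Compressing to the $m$-th summand gives completely positive maps $\Psi_m$ with $\|\Psi_m(f)-\phi^{(m)}(f)\|\to0$ for all $f\in G.$ By Stinespring's theorem, $\Psi_m=W_m^*h_m(\,\cdot\,)W_m$ for unital representations $h_m.$ Then $\|W_m^*W_m-1\|\to0$ and $\|h_m(f)W_m-W_m\phi^{(m)}(f)\|\to0.$ Replacing $W_m$ by $W_m(W_m^*W_m)^{-1/2},$ we contradict the lower bound $\ep_0$ just proved. Invertible extensions have completely positive lifts \cite{Ar}, so ${\rm Ext}(C^*(\F_2\times\F_2))$ is not a group.
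\end{exm}

For commutators of norm at most $\dt=2m^{-1/2},$ the matrices above have size $n$ with $\log n=O(\dt^{-2}).$ The next proposition shows that no such example exists when $\log n=o(\dt^{-2}).$

\begin{prop}\label{Psharp}
Let $n\ge2$ and $\dt>0.$ Let $u_1,\dots,u_p,v_1,\dots,v_p\in U(M_n)$ satisfy $\|u_kv_l-v_lu_k\|_2\le\dt$ for all $k,l.$ Then there are unitaries $a_k,b_k$ on a space $K$ of dimension $n^3,$ with $a_kb_l=b_la_k$ for all $k,l,$ and an isometry $W:\C^n\to K$ such that
\[
\|a_kW-Wu_k\|_2,\ \|b_kW-Wv_k\|_2\ \le\ 3p^{1/4}(\dt^2\log n)^{1/6}\qquad(1\le k\le p).
\]
\end{prop}

\begin{proof}
Let $E=\C^n.$ Let $\mu$ be the probability measure on $U(M_n)$ which puts mass $1/2$ at $1$ and mass $1/(4p)$ at each of $u_k$ and $u_k^*.$ Put $\Lambda(x)=\int wxw^*\,d\mu(w).$ As an operator on $L^2(M_n,\tr),$ it satisfies $0\le\Lambda\le1$ and $\la(1-\Lambda)v_k,v_k\ra\le\dt^2/4.$ For integers $t\ge0$ consider the density matrices $\rho_t=(\Lambda^t\ot{\rm id})(\Pi_E)$ on $E\ot\bar E.$ Since $1-\Lambda^t\le t(1-\Lambda),$
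\begin{equation}\label{sharp1}
\Tr(\rho_t(v_k\ot\bar v_k))=\la\Lambda^tv_k,v_k\ra\ge1-t\dt^2/4 .
\end{equation}

Write $\rho^w=(w\ot1)\rho(w\ot1)^*.$ The von Neumann entropy ${\rm Ent}(\rho_t)$ lies between $0$ and $2\log n.$ The increment ${\rm Ent}(\rho_{t+1})-{\rm Ent}(\rho_t)$ is the $\mu$-average of the relative entropies of $\rho_t^w$ with respect to $\rho_{t+1}.$ By Pinsker's inequality it is at least $\frac12\int\|\rho_t^w-\rho_{t+1}\|_1^2\,d\mu(w),$ where $\|\cdot\|_1$ is the trace norm. Let $T=\lceil\dt^{-4/3}(\log n)^{1/3}\rceil.$ For some $t<T$ the increment is at most $2(\log n)/T.$ Taking $w=1$ and $w=u_k,$ we get
\begin{equation}\label{sharp2}
\|\rho_t^{u_k}-\rho_t\|_1\le8(p(\log n)/T)^{1/2}\le8p^{1/2}(\dt^2\log n)^{1/3}.
\end{equation}

Let $\eta=\rho_t^{1/2}\in E\ot\bar E\ot\bar E\ot E.$ By \eqref{sharp1}, \eqref{sharp2} and Theorem \ref{Tstd},
\begin{align*}
\|(v_k\ot\bar v_k\ot1\ot1)\eta-\eta\|^2&\le t\dt^2/2\le(\dt^2\log n)^{1/3},\\
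\|(u_k\ot1\ot\bar u_k\ot1)\eta-\eta\|^2&\le8p^{1/2}(\dt^2\log n)^{1/3}.
\end{align*}
The vector state of $\eta$ on the first leg is $\tr.$ So $\bar\eta,$ viewed as an operator from $E$ to $K=E\ot E\ot\bar E,$ equals $n^{-1/2}W$ for an isometry $W.$ Take $a_k=1\ot u_k\ot1$ and $b_k=v_k\ot1\ot1.$
\end{proof}

\begin{rem}
For an arbitrary countable non-amenable group $G,$ Corollary \ref{Cchar} gives full almost representations, far from representations, of the cone over $C^*(G)\omin C^*(G).$ We have not shown that the group $G\times G$ itself always has such almost representations, as it does for $G=\F_2$ by Example \ref{Exfull}.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Ar} W. Arveson, {\it Notes on extensions of $C^*$-algebras}, Duke Math. J. {\bf 44} (1977), 329--355.

\bibitem{Be} M. E. B. Bekka, {\it Amenable unitary representations of locally compact groups}, Invent. Math. {\bf 100} (1990), 383--401.

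\bibitem{BO} N. P. Brown and N. Ozawa, {\it $C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem{CE} M.-D. Choi and E. G. Effros, {\it The completely positive lifting problem for $C^*$-algebras}, Ann. of Math. {\bf 104} (1976), 585--609.

\bibitem{Co} A. Connes, {\it Classification of injective factors}, Ann. of Math. {\bf 104} (1976), 73--115.

\bibitem{ES} D. Enders and T. Shulman, {\it On the (local) lifting property}, arXiv preprint, 2024.

\bibitem{FW} F. Fournier-Facio and R. Willett, {\it The Local Lifting Property, Property FD, and stability of approximate representations}, arXiv:2603.18456.

\bibitem{GL} D. Gaboriau and R. Lyons, {\it A measurable-group-theoretic solution to von Neumann's problem}, Invent. Math. {\bf 177} (2009), 533--540.

\bibitem{Ha1} U. Haagerup, {\it The standard form of von Neumann algebras}, Math. Scand. {\bf 37} (1975), 271--283.

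\bibitem{Ha2} U. Haagerup, {\it Injectivity and decomposition of completely bounded maps}, Lecture Notes in Math. 1132, Springer, 1985, 170--222.

\bibitem{Has} M. B. Hastings, {\it Random unitaries give quantum expanders}, Phys. Rev. A {\bf 76} (2007), 032315.

\bibitem{Io} A. Ioana, {\it Almost commuting matrices and stability for product groups}, arXiv:2108.09589.

\bibitem{ISW} A. Ioana, P. Spaas and M. Wiersma, {\it Cohomological obstructions to lifting properties for full $C^*$-algebras of property {\rm (T)} groups}, Geom. Funct. Anal. {\bf 30} (2020), 1402--1438.

\bibitem{JNVWY} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, ${\rm MIP}^*={\rm RE},$ arXiv:2001.04383.

\bibitem{Ki} E. Kirchberg, {\it On non-semisplit extensions, tensor products and exactness of group $C^*$-algebras}, Invent. Math. {\bf 112} (1993), 449--489.

\bibitem{Lin} H. Lin, {\it Almost representations}, arXiv preprint, February 2025.

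\bibitem{Oz1} N. Ozawa, {\it About the QWEP conjecture}, Internat. J. Math. {\bf 15} (2004), 501--530.

\bibitem{Oz2} N. Ozawa, {\it Tsirelson's problem and asymptotically commuting unitary matrices}, J. Math. Phys. {\bf 54} (2013), 032202.

\bibitem{Pi1} G. Pisier, {\it Quantum expanders and geometry of operator spaces}, J. Eur. Math. Soc. {\bf 16} (2014), 1183--1219.

\bibitem{Pi2} G. Pisier, {\it Tensor products of $C^*$-algebras and operator spaces: the Connes--Kirchberg problem}, Cambridge Univ. Press, 2020.

\bibitem{Ta} M. Takesaki, {\it Theory of operator algebras II}, Springer, 2003.

\bibitem{Th} A. Thom, {\it Examples of hyperlinear groups without factorization property}, Groups Geom. Dyn. {\bf 4} (2010), 195--208.

\bibitem{Vo} D. Voiculescu, {\it A note on quasi-diagonal $C^*$-algebras and homotopy}, Duke Math. J. {\bf 62} (1991), 267--271.

\bibitem{Wi} R. Willett, {\it Conditional representation stability, classification of $*$-homomorphisms, and relative eta invariants}, arXiv:2408.13350.

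\end{thebibliography}

\end{document}
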